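\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{{\rm e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}_d}
\newcommand{\vep}{\varepsilon}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\emp}{{\rm emp}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\convp}{\stackrel{\mathbb P}{\longrightarrow}}

\begin{document}

\title[Metastability exponents on random regular graphs]{Metastability exponents for random cluster models on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the random $d$-regular graph with $n$ vertices, the random cluster model with $q>2$ has a first-order phase transition, around which its Glauber dynamics and the Swendsen--Wang dynamics are exponentially slow. We identify the exponential rate. Let $\Delta$ be the difference between the Bethe free energies of the metastable phase and of the {\em unstable} fixed point of belief propagation. We prove that the mixing time is $\e^{n\Delta+o(n)}$ whenever the unstable fixed point is non-reconstructible. For $q\leq 15$ and all $d\geq 3$, this covers the entire metastable region, with or without an external field.

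Some such condition is necessary. We show that $\Delta$ is always a lower bound on the rate, and that it is strictly too small beyond the Kesten--Stigum bound. At the critical temperature, the formula holds precisely when $q\leq q_\star(d)$, for an explicit $q_\star(d)$ with $q_\star(3)\approx 99.07$. We also prove the corresponding results for the mixing and nucleation times of the Ising model.
\end{abstract}

\maketitle

\section{Random cluster dynamics}
This section introduces the problem and the models, and contains our main results.

\subsection{Introduction and motivation}
The equilibrium theory of Potts and random cluster models on random regular graphs is well developed \cite{BenBorCsi23,DemMonSlySun14,GalSteVigYan16,HelJenPer23}. Can and van der Hofstad \cite{CanHof25} extend the rank-2 approximation of Bencs, Borb\'enyi and Csikv\'ari \cite{BenBorCsi23} to external fields. They thereby express the pressure through that of an Ising model, and find a curve of first-order transitions for every $q>2$. Near this curve, belief propagation has three fixed points. Two of them describe the disordered and the ordered phase. The third is unstable, and does not affect the pressure.
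\smallskip

The dynamics is known to be slow in this region. Without external field, the random cluster Glauber dynamics mixes rapidly for $\beta<\beta_u$ \cite{BlaGhe21} and for $\beta>\beta_s$ \cite{Li26}, where $\beta_u<\beta_s$ are two thresholds on the regular tree. In between, Coja-Oghlan et al.\ \cite{CojGalGolRavSteVig23} prove that the Swendsen--Wang dynamics needs time $\e^{\Omega(n)}$; see also \cite{HelJenPer23} for large $q$. The basic quantitative question in metastability is then {\em what the exponential rate is}.
\smallskip

On the complete graph, such rates are computed by projecting the dynamics onto the order parameter \cite{BovHol15}. No such projection exists on a sparse graph. A bottleneck gives a lower bound, but for a matching upper bound one has to show that the dynamics actually crosses this bottleneck, and that the graph contains no deeper trap. Even for the Ising model, the results that we know of concern the limit of zero temperature \cite{Domm17,DomHolJovNar17}, or an annealed dynamics and quenched lower bounds \cite{CanHofKum21}. For a recent numerical study, see \cite{CipRicZam26}.
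\smallskip

In this paper, we determine the rate at fixed positive temperature, in terms of the third fixed point. We also show that this description breaks down when $q$ is large.

\subsection{Model}
Fix $d\geq 3$. Let $G_n=(V_n,E_n)$ be a uniformly random simple $d$-regular graph on $n$ vertices, where $dn$ is even, and let $\T$ be the $d$-regular tree with root $o$. We write whp for `with probability tending to one'. Positive constants $c,C$ do not depend on $n$, and may change from line to line.
\medskip

\paragraph{\bf The random cluster model and its dynamics.}
Fix a real $q>2$, an inverse temperature $\beta>0$ and a field $B\geq 0$. Put $\kappa=q-1$ and $w=\e^\beta-1$. As in \cite{CanHof25}, the random cluster measure on edge sets $\omega\subseteq E_n$ is
\begin{equation}\label{rc}
\phi_n(\omega)\propto w^{|\omega|}\prod_{K}\big(1+\kappa\,\e^{-B|K|}\big),
\end{equation}
where the product runs over the clusters $K$ of $(V_n,\omega)$, and $|K|$ is the number of vertices of $K$. In the {\em Glauber dynamics}, each edge is resampled at rate one from its conditional law given the other edges. The mixing time $\tmix$ is the first time at which the total variation distance to equilibrium is at most $1/4$ from every starting point.
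\medskip

\paragraph{\bf The Bethe barrier.}
The belief propagation equation and the Bethe functional are
\begin{align}
y&=\e^B\Big(\frac{(1+w)y+\kappa}{y+\kappa+w}\Big)^{d-1},\label{bp}\\
\Phi(y)&=\log\Big[\e^B\big((1+w)y+\kappa\big)^d+\kappa(y+\kappa+w)^d\Big]-\frac d2\log\Big[(y+\kappa)^2+w(y^2+\kappa)\Big].\nonumber
\end{align}
Equation \eqref{bp} has at most three positive solutions. The {\em metastable region} $\mathcal M$ is the set of $(\beta,B)$ for which it has three solutions $1\leq y_-<y_0<y_+$. For $B=0$, this is the interval $\beta_u<\beta<\beta_s=\log(1+q/(d-2))$, on which $y_-=1$; see \cite{Hagg96}. This interval contains the critical value
\[
\beta_c=\log\frac{q-2}{\kappa^{1-2/d}-1}.
\]
On $\mathcal M$, we define the {\em Bethe barrier} by
\begin{equation}\label{barrier}
\Delta=\min\{\Phi(y_-),\Phi(y_+)\}-\Phi(y_0)>0.
\end{equation}

\paragraph{\bf The saddle.}
We call {\em saddle} the stationary $\T$-indexed Markov chain with states $\pm$ and transition probabilities
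\[
P(+,+)=\frac{(1+w)y_0}{(1+w)y_0+\kappa},\qquad P(-,+)=\frac{y_0}{y_0+\kappa+w}.
\]
Its second eigenvalue is $\varrho=P(+,+)-P(-,+)$. A $\T$-indexed chain is {\em non-reconstructible} when the spin at $o$ is asymptotically independent of the spins at distance $r$, as $r\to\infty$.
\medskip

\paragraph{\bf Organisation.}
We state the results for the random cluster model in Section \ref{sec-main} and for the Ising model in Section \ref{sec-ising}, and discuss them in Section \ref{sec-disc}. Section \ref{sec-static} contains the equilibrium estimates. We analyse the Ising dynamics in Section \ref{sec-dyn}, and transfer the results to the random cluster model in Section \ref{sec-rank2}.

\subsection{Main results for random cluster dynamics}\label{sec-main}
Our main result identifies the exponential rate of the mixing time:

\begin{theorem}[Metastability exponent of the random cluster model]\label{thm-rc}
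Let $d\geq 3$, $q>2$ and $(\beta,B)\in\mathcal M$.
\begin{itemize}
\item[(a)] For every $\vep>0$, whp $\tmix\geq \e^{n(\Delta-\vep)}$.
\item[(b)] If the saddle is non-reconstructible, then
\begin{equation}\label{main}
\frac1n\log\tmix\convp\Delta.
\end{equation}
\item[(c)] If $(d-1)\varrho^2>1$, then there is a $c>0$ such that whp $\tmix\geq\e^{n(\Delta+c)}$.
\end{itemize}
\end{theorem}

We next make the condition in (b) explicit. Let $q_\star(d)$ be the unique $q>2$ for which
\begin{equation}\label{qstar}
\frac{\kappa^{1/d}(\kappa-1)}{\kappa-\kappa^{2/d}}=\frac{\sqrt{d-1}+1}{\sqrt{d-1}-1}.
\end{equation}

\begin{corollary}[Range of the Bethe formula]\label{cor-range}
Let $d\geq 3$ and $q>2$.
\begin{itemize}
\item[(a)] Formula \eqref{main} holds on all of $\mathcal M$ when
\begin{equation}\label{smallq}
\kappa+\kappa^{-1}\leq 4\sqrt{d-1}+6+4/\sqrt{d-1}.
\end{equation}
This includes all $q\leq 15$, and all $q\leq 4\sqrt{d-1}+7$.
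\item[(b)] For $B=0$ and every $q$, it holds for all $\beta\in(\beta_u,\beta_s)$ that are sufficiently close to $\beta_u$ or to $\beta_s$.
\item[(c)] For $B=0$ and $\beta=\beta_c$, it holds if and only if $q\leq q_\star(d)$.
\end{itemize}
\end{corollary}

\begin{corollary}[Swendsen--Wang dynamics]\label{cor-sw}
For integer $q\geq 3$ and $B=0$, Theorem \ref{thm-rc} and Corollary \ref{cor-range} also hold for the mixing time of the Swendsen--Wang dynamics of the $q$-state Potts model.
\end{corollary}

\begin{remark}[Values at the critical point]
{\rm For $B=0$ and $\beta=\beta_c$, we have $y_0=\kappa^{1-1/d}$, so that $\Delta=\Phi(1)-\Phi(\kappa^{1-1/d})$. For $q=d=3$, this is about $2.5\cdot10^{-4}$. Further, $q_\star(3)\approx99.07$, and $\log q_\star(d)\sim2\sqrt d$ as $d\to\infty$.}\hfill$\blacktriangleleft$
\end{remark}

\subsection{Results for Ising dynamics}\label{sec-ising}
For $J>0$ and $h\in\mathbb R$, the Ising measure $\pi$ on $\{+,-\}^{V_n}$ is proportional to
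\[
W(\sigma)=\exp\Big(J\sum_{uv\in E_n}\sigma_u\sigma_v+h\sum_{v\in V_n}\sigma_v\Big).
\]
Its Glauber dynamics resamples each spin at rate one. Put
\[
\vartheta=\tanh J,\qquad F(x)={\rm artanh}(\vartheta\tanh x),\qquad g(x)=h+(d-1)F(x),
\]
and
\[
\varphi(x)=\log\sum_{\sigma=\pm1}\e^{h\sigma}\big(2\cosh(x+J\sigma)\big)^d-\frac d2\log\big(2\e^J\cosh 2x+2\e^{-J}\big).
\]
Let $\nu_x$ be the $\T$-indexed Markov chain whose law on an edge is
$\xi_x(\sigma,\sigma')\propto\e^{J\sigma\sigma'+x(\sigma+\sigma')}$.
Its mean spin is $m(x)=\tanh(x+F(x))$, and its second eigenvalue is $F'(x)$. When $g$ has three fixed points $x_-<x_0<x_+$, we abbreviate $\nu_i=\nu_{x_i}$, $m_i=m(x_i)$ and $\varphi_i=\varphi(x_i)$ for $i\in\{-,0,+\}$. We write $\bar\sigma$ for the average spin of a configuration $\sigma$.

\begin{theorem}[Metastability exponents of the Ising model]\label{thm-ising}
Suppose that $g$ has three fixed points. Then statements {\rm(a)--(c)} of Theorem \ref{thm-rc} hold for the Ising Glauber dynamics, with saddle $\nu_0$, with $\varrho=F'(x_0)$, and with $\Delta=\min\{\varphi_-,\varphi_+\}-\varphi_0$.

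Further, fix $a\in(m_0,m_+)$, and let $\tau$ be the first time at which the dynamics started from the all-minus configuration has average spin at least $a$. If $\nu_0$ is non-reconstructible, then
\[
\frac1n\log\tau\convp\varphi_--\varphi_0.
\]
\end{theorem}

By Lemma \ref{lem-nonrec} below, $\nu_0$ is non-reconstructible for every $h$ when $(d-1)\vartheta^2<1$. For $h=0$, it is non-reconstructible precisely when $(d-1)\vartheta^2\leq1$ \cite{BleRuiZag95}.

\subsection{Discussion and open problems}\label{sec-disc}
We now explain the proof, compare it with earlier work, and list what remains open.
\medskip

\paragraph{\bf Idea of the proof.}
The main step is Proposition \ref{prop-leave}. It states that, from any configuration that locally looks like the saddle, the dynamics reaches {\em either} phase in bounded time with probability $\e^{-o(n)}$. Reversing the path to one phase, and then following the path to the other, gives a crossing whose cost is exactly the barrier. Monotonicity then excludes deeper traps, so that we never need to describe the other local optima of the free energy.
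\medskip

\paragraph{\bf Relation to the literature.}
The closest earlier work is by Gheissari, Perkins and Yap \cite{GhePerYap25}. Below the zero-field reconstruction threshold, they identify the free energy and the local limit of the Ising model at fixed magnetisation, and deduce sub-exponential mixing from a uniformly random start. In that range of temperatures, our Lemma \ref{lem-lower} is essentially their result. We prove it under non-reconstruction of the single state at hand, by a planting argument in the spirit of \cite{CojEftJaaKanKap18}.

Several other ingredients have a history. The criterion in Lemma \ref{lem-nonrec} is of the type found in \cite{MarSinWei07}. Spectral obstructions to processes on random regular graphs appear in \cite{BacSze18}, and increasing eigenfunctions in \cite{Nacu03}. The use of entropy dissipation goes back to Holley \cite{Holl71}; see \cite{Shri23} for trees. Our escape from the saddle is modelled on the connecting orbits of monotone dynamical systems \cite{DanHes91}. The two-spin representation in Section \ref{sec-rank2} is that of \cite{BenBorCsi23,CanHof25}, which we apply to the dynamics rather than to the partition function.
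\medskip

\paragraph{\bf Beyond non-reconstruction.}
We do not identify the rate in Theorem \ref{thm-rc}(c). There, the random graph carries no configuration that looks like the saddle, and we expect the rate to be given by a spin-glass problem akin to minimum bisection. Away from $h=0$, there can also be a window between the reconstruction and Kesten--Stigum thresholds, in which we only have the lower bound.
\medskip

\paragraph{\bf Other dynamics and other graphs.}
The single-spin Glauber dynamics of the Potts model is not monotone, and our upper bound does not cover it. For non-constant degrees, the saddle becomes a solution of a distributional recursion, and the first moment should no longer locate the bottleneck. Both extensions are open.

\section{The three Bethe states of the Ising model}\label{sec-static}
In Sections \ref{sec-static} and \ref{sec-dyn}, we assume that $g$ has three fixed points. The function $F'$ is even, positive and strictly decreasing on $[0,\infty)$, with $F'(0)=\vartheta$. Hence $g(x)>x$ on $(-\infty,x_-)\cup(x_0,x_+)$, while $g(x)<x$ on $(x_-,x_0)\cup(x_+,\infty)$, and $g'<1$ outside $(x_-,x_+)$.

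\subsection{Gibbs measures on the tree}
A measure on $\{+,-\}^{\T}$ is {\em invariant} if it is preserved by all automorphisms of $\T$. We write $\succeq$ for stochastic domination. The measures $\nu_-,\nu_0,\nu_+$ are invariant Gibbs measures, and $\nu_+$ is the maximal Gibbs measure.

For a configuration $\sigma$ and a directed edge $(u,v)$, define the {\em messages}
\begin{equation}\label{messages}
x^0_{u\to v}=\sigma_u\cdot\infty,\qquad x^{r+1}_{u\to v}=h+\sum_{u'\sim u,\,u'\neq v}F(x^r_{u'\to u}).
\end{equation}
They are increasing in $\sigma$ and in $h$, and uniformly bounded for $r\geq1$.

\begin{lemma}[Non-reconstruction]\label{lem-nonrec}
Let $x$ be a fixed point of $g$. Then $\nu_x$ is non-reconstructible if and only if $x^r_{u\to v}\to x$ in $\nu_x$-probability. This holds when $(d-1)F'(x)\vartheta<1$, and in particular for $x=x_\pm$.
\end{lemma}

\begin{proof}
Consider the subtree that hangs from $u$ away from $v$, and write $x^r=x^r_{u\to v}$. Let $\pp_\pm$ be the law under $\nu_x$ of the spins at depth $r$ in this subtree, given $\sigma_u=\pm$. By Bayes' rule, $d\pp_+/d\pp_-=\e^{2(x^r-x)}$, which proves the equivalence.

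Put $D_r=\E_+[x^r]-\E_-[x^r]$. Since $\pp_+\succeq\pp_-$ and $z\mapsto\vartheta z-F(z)$ is increasing,
\[
D_{r+1}=(d-1)F'(x)\big(\E_+[F(x^r)]-\E_-[F(x^r)]\big)\leq(d-1)F'(x)\vartheta D_r.
\]
Under the stated condition, $D_r=\E_-[(\e^{2(x^r-x)}-1)(x^r-x)]$ thus tends to zero. Therefore $x^r\to x$ in probability under $\pp_-$, and hence also under $\pp_+$.
\end{proof}

\begin{lemma}[Gibbs measures above the saddle]\label{lem-above}
Assume that $\nu_0$ is non-reconstructible. Let $\gamma\geq0$, and let $\mu\succeq\nu_0$ be an invariant Gibbs measure for the field $h+\gamma$. If $\gamma>0$, then $\mu(\sigma_o)\geq m_+$. If $\gamma=0$, then $\mu$ is a mixture of $\nu_0$ and $\nu_+$.
\end{lemma}

\begin{proof}
Define the messages with the field $h+\gamma$. Given the spins at distance at least $r$ from an edge $uv$, the law of $(\sigma_u,\sigma_v)$ under $\mu$ is proportional to
\[
\exp\big(J\sigma_u\sigma_v+x^r_{u\to v}\sigma_u+x^r_{v\to u}\sigma_v\big).
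\]
By backward martingale convergence, the messages have $\mu$-a.s.\ limits $x_{u\to v}$. These satisfy the recursion in \eqref{messages}, and determine the conditional law given the tail $\sigma$-field. Monotonicity, the assumption $\mu\succeq\nu_0$ and Lemma \ref{lem-nonrec} give $x_{u\to v}\geq x_0$ a.s.

If $\gamma>0$, then $g(z)+\gamma>z$ on $[x_0,x_+]$. Iterating the recursion gives $x_{u\to v}\geq x_+$, and so $\mu(\sigma_o)\geq m_+$.

If $\gamma=0$, then also $x_{u\to v}\leq x_+$. By invariance, all messages have the same law, and taking expectations in the recursion yields $\mu(g(x_{u\to v})-x_{u\to v})=0$. Since $g(z)>z$ on $(x_0,x_+)$, every message equals $x_0$ or $x_+$. In either case, all its inputs have that same value. As $d\geq3$, any two messages leaving a vertex have an input in common. Thus all messages on the tree are equal, and the conditional law given the tail is $\nu_0$ or $\nu_+$.
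\end{proof}

\subsection{First moment bounds}
We generate $G_n$ by the configuration model, i.e., by a uniform pairing of $dn$ half-edges. The probability of simplicity is bounded away from zero, so statements that hold whp carry over to simple graphs.

The {\em empirical law} $\emp(\sigma)$ of a configuration on $G_n$ is the invariant measure obtained by lifting $\sigma$ along a uniformly random covering map $\T\to G_n$. Fix a metric ${\rm dist}$ for weak convergence. Write $Z(A)=\sum_{\sigma\in A}W(\sigma)$ and, for $i\in\{-,0,+\}$,
\[
I_i=\{\sigma\colon|\bar\sigma-m_i|\leq n^{-1/3}\},\qquad A_i(\delta)=\{\sigma\colon{\rm dist}(\emp(\sigma),\nu_i)\leq\delta\}.
\]

\begin{lemma}[Upper bounds on restricted partition functions]\label{lem-upper}
For every $\delta>0$, there is a $c>0$ such that whp
\begin{gather*}
Z(I_0)\leq\e^{n(\varphi_0+\delta)},\qquad Z(\bar\sigma\leq m_0)\leq\e^{n(\varphi_-+\delta)},\\
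Z(I_i\setminus A_i(\delta))\leq\e^{n(\varphi_i-c)}\qquad\text{for }i\in\{-,0,+\}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\xi$ be a possible empirical law of the two spins on a uniform directed edge, with marginal $p$. Let $H$ denote entropy. By Stirling's formula, the expected total weight of the configurations with edge law $\xi$ is $\e^{n\mathcal B(\xi)+O(\log n)}$, where
\[
\mathcal B(\xi)=\tfrac d2\big(H(\xi)+J\xi(\sigma\sigma')\big)-(d-1)H(p)+h\,p(\sigma);
\]
see also \cite{DemMonSlySun14}. For fixed mean spin $m(x)$, the function $\mathcal B$ is strictly concave, with maximiser $\xi_x$. Denote the maximum by $f(m(x))$. Direct computation gives $f'(m(x))=g(x)-x$ and $f(m_i)=\varphi_i$. Thus $f$ has local maxima at $m_\pm$, a local minimum at $m_0$, and no other critical points. The first two bounds follow from Markov's inequality.

For the last bound, edge laws that stay away from $\xi_{x_i}$ contribute exponentially less than $\e^{n\varphi_i}$. Fix instead $\sigma$ and an edge law $\xi$ close to $\xi_{x_i}$. The weight is then constant, and the pairing is uniform among those with edge law $\xi$. It can be generated by choosing uniformly which half-edges of each sign lie in edges with unequal spins, followed by three uniform matchings. Exploring a neighbourhood shows that the mean of $\emp(\sigma)$ is asymptotically the Markov chain with edge law $\xi$. A transposition in this construction changes the average of a bounded local function by $O(1/n)$. By Azuma's inequality, $\sigma\notin A_i(\delta)$ therefore has exponentially small probability. We conclude by Markov's inequality.
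\end{proof}

\begin{lemma}[The saddle is absent beyond the Kesten--Stigum bound]\label{lem-ks}
If $(d-1)F'(x_0)^2>1$, then there is a $c>0$ such that whp $Z(I_0)\leq\e^{n(\varphi_0-c)}$.
\end{lemma}

\begin{proof}
Let $M_k$ be the matrix that counts non-backtracking walks of length $k\geq2$. It is obtained by applying the polynomial $(d-1)^{k/2}(U_k-U_{k-2}/(d-1))$ to the adjacency matrix divided by $2\sqrt{d-1}$, where $U_k$ is the Chebyshev polynomial of the second kind.

For $\sigma\in I_0$, put $s_v=(\sigma_v-m_0)/\sqrt{1-m_0^2}$. This vector has average $o(1)$ and squared norm $n+o(n)$. By Friedman's theorem \cite{Frie08}, whp all non-trivial eigenvalues of $G_n$ have modulus at most $2\sqrt{d-1}+o(1)$. Hence, uniformly over $\sigma\in I_0$,
\[
n^{-1}\langle s,M_ks\rangle\leq2(k+1)(d-1)^{k/2}+o(1).
\]
The left-hand side is the expectation under $\emp(\sigma)$ of a local function, whose expectation under $\nu_0$ equals $d(d-1)^{k-1}F'(x_0)^k$. For large $k$, this exceeds the right-hand side. Thus, for small $\delta$, whp $I_0\cap A_0(\delta)$ is empty, and Lemma \ref{lem-upper} applies.
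\end{proof}

\subsection{Quenched equals annealed under non-reconstruction}
We next prove the matching lower bound:

\begin{lemma}[Lower bound on restricted partition functions]\label{lem-lower}
Let $i\in\{-,0,+\}$, and assume that $\nu_i$ is non-reconstructible. Then, for every $\delta>0$, whp $Z(A_i(\delta))\geq\e^{n(\varphi_i-\delta)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-upper}, it suffices to prove the bound for $Z(I_i)$. Let $p$ be the single-spin law of $\nu_i$, and put $s=(\sigma-m_i)/\sqrt{1-m_i^2}$ and $\rho=F'(x_i)>0$. Then $\xi_{x_i}(\sigma,\sigma')=p(\sigma)p(\sigma')(1+\rho ss')$. Since $x_i$ is a fixed point, on every $d$-regular multigraph,
\begin{equation}\label{weight}
\prod_vp(\sigma_v)\prod_{uv}(1+\rho s_us_v)=\e^{-n\varphi_i}W(\sigma).
\end{equation}

\paragraph{\bf The planted pairing.}
Let $\pp_0$ be the law of the uniform pairing, with its pairs listed in uniformly random order. We define a second law $\pp_1$ as follows. Draw i.i.d.\ spins from $p$, and give each half-edge the value $s$ of its vertex. After $k$ steps, there are $\ell_k=dn-2k$ unpaired half-edges, and we pair two of them, $a$ and $b$, with probability
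\[
\binom{\ell_k}2^{-1}\frac{1+\rho s_as_b}{N_k},\qquad\text{where}\qquad N_k=1+\rho\bar s_k^2+\rho\,\frac{\bar s_k^2-\overline{s^2}_k}{\ell_k-1}.
\]
Here $\bar s_k$ and $\overline{s^2}_k$ are the averages of $s$ and $s^2$ over the unpaired half-edges. Let $\mathcal F_k$ be generated by the first $k$ pairs, {\em without} the spins. We claim that the laws of the ordered pairings satisfy
\begin{equation}\label{kl}
\KL(\pp_1\|\pp_0)=o(n).
\end{equation}

\paragraph{\bf Proof of \eqref{kl}.}
Fix $\vep>0$, and let $k_\vep=\lfloor(1-\vep)dn/2\rfloor$. Up to step $k_\vep$, the increments of $\bar s_k$ are $O(1/n)$. Given the spins and the past, their mean is $O((|\bar s_k|+1/n)/n)$. By the inequalities of Azuma and Gronwall, the event
\[
\mathcal G=\Big\{\max_{k\leq k_\vep}|\bar s_k|\leq n^{-1/3}\Big\}
\]
fails with probability $O(\e^{-cn^{1/3}})$.

We use the chain rule for relative entropy, and bound each term by a $\chi^2$-distance. Every term is at most $C$. For $k\leq k_\vep$, the term corresponding to $k$ is at most
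\begin{equation}\label{chi}
\rho^2\,\E_1\Big[\E_1[s_as_b\mid\mathcal F_k]^2\Big]+o(1),
\end{equation}
where $\{a,b\}$ is a uniform pair of unpaired half-edges. As $\vep$ is arbitrary, it suffices to show that \eqref{chi} vanishes uniformly in $k\leq k_\vep$. Consider the ball of radius $r$ around the vertex of $a$, in the graph formed by the first $k$ pairs. We need two observations.

First, whp this ball is a tree, and given its shape the spins are asymptotically distributed as the restriction of $\nu_i$ to that tree. Indeed, as long as $|\bar s_j|\leq n^{-1/3}$, a given unpaired half-edge is used in the next step with probability $(2/\ell_j)(1+O(n^{-1/3}))$, whatever its spin. A given pair is chosen with its $\pp_0$-probability times $(1+\rho ss')(1+O(n^{-1/3}))$. Now specify the labelled ball, its spins, and the steps at which its edges appear, and multiply these probabilities over all steps. The result is the $\pp_0$-probability of the ball and the steps, times
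\[
(1+o(1))\prod p(\sigma_v)\prod(1+\rho s_us_v),
\]
with products over the ball, up to an additive error $O(\e^{-cn^{1/3}})$. Summing over the polynomially many specifications proves the observation.

Second, the law of the spins given $\mathcal F_k$ is proportional to
\[
\prod_vp(\sigma_v)\prod_{\text{first $k$ pairs}}(1+\rho s_us_v)\Big/\prod_{j<k}N_j.
\]
On $\mathcal G$, changing boundedly many spins changes each $N_j$ by $O(n^{-4/3})$, and thus the denominator by a factor $1+o(1)$. Hence, given $\mathcal F_k$ and all spins outside the interior of the ball, the spins in the interior have, up to $o(1)$, their conditional law under $\nu_i$ given the boundary of the ball.

The vertex of $b$ lies outside the ball with probability $1-O(1/n)$. Conditioning on the outside spins, the two observations give
\[
\E_1\big|\E_1[s_as_b\mid\mathcal F_k]\big|\leq C\,\nu_i\Big(\big|\nu_i(s_o\mid\text{spins at distance $r$})\big|\Big)+o(1).
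\]
Here we used Jensen's inequality to pass from a subtree to $\T$. By non-reconstruction, the first term tends to zero as $r\to\infty$. This proves \eqref{kl}.
\medskip

\paragraph{\bf Completion of the proof.}
As $\rho>0$, we have $N_k\geq\max\{c,1-C/\ell_k\}$, so that $\prod_kN_k\geq n^{-C}$ for large $n$. By \eqref{weight}, every spin configuration $\sigma$ and ordered pairing $G$ satisfy
\[
\pp_1(\sigma,G)\leq n^C\,\pp_0(G)\,\e^{-n\varphi_i}W(\sigma).
\]
Let $\mathcal E=\{Z(I_i)\geq\e^{n(\varphi_i-\delta/2)}\}$. Summing the above inequality gives
\[
\pp_1(\mathcal E^c)\leq\pp_1(\sigma\notin I_i)+n^C\e^{-\delta n/2}=o(1).
\]
By the entropy inequality and \eqref{kl},
\[
\log(1/\pp_0(\mathcal E))\leq\frac{\KL(\pp_1\|\pp_0)+\log2}{\pp_1(\mathcal E)}=o(n).
\]
Finally, switching two pairs changes $\log Z(I_i)$ by at most $4J$. By Azuma's inequality, deviations of order $n$ from its mean have exponentially small $\pp_0$-probability. Since $\pp_0(\mathcal E)=\e^{-o(n)}$, it follows that whp $Z(I_i)\geq\e^{n(\varphi_i-\delta)}$.
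\end{proof}

\paragraph{\bf Convention.}
Whp, $G_n$ has $o(n)$ cycles of any fixed length, and every set $U$ of at most $n/2$ vertices has at least $c|U|$ boundary edges \cite{Boll88}. By passing to almost surely convergent subsequences, we may from now on treat $(G_n)$ as a deterministic sequence with these two properties. We may also assume that the applicable conclusions of Lemmas \ref{lem-upper}--\ref{lem-lower} hold for all large $n$. Choosing $\delta_n\to0$ slowly enough and writing $A_i=A_i(\delta_n)$, we then have
\begin{equation}\label{Ai}
Z(A_i)\geq\e^{n\varphi_i-o(n)}
\end{equation}
for $i=\pm$, and also for $i=0$ when $\nu_0$ is non-reconstructible.

\section{Crossing the saddle: Proof of Theorem \ref{thm-ising}}\label{sec-dyn}
Let $P_t$ be the transition kernel of the Ising Glauber dynamics on $G_n$, and let $\lambda$ be its spectral gap. We write $\oplus$ and $\ominus$ for the constant configurations. The smallest stationary probability is at least $\e^{-Cn}$, so that \cite{LevPer17}
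\begin{equation}\label{gapmix}
c/\lambda\leq\tmix\leq Cn/\lambda.
\end{equation}
It therefore suffices to estimate $\lambda$. We couple chains with different starting points and fields by using the same clocks and the same uniform variables. This coupling is monotone.

\subsection{The lower bounds}\label{sec-lb}
Let $L=\{\bar\sigma\leq m_0\}$. For large $n$, we have $A_-\subseteq L$ and $A_+\subseteq L^c$, and the chain can leave $L$ only from $I_0$. Taking the indicator of $L$ as a test function gives
\begin{equation}\label{isinglb}
\frac1\lambda\geq\frac{\pi(L)\pi(L^c)}{n\pi(I_0)}\geq\frac{\min\{Z(A_-),Z(A_+)\}}{2nZ(I_0)}.
\end{equation}
Together with \eqref{Ai}, part (a) follows from Lemma \ref{lem-upper}, and part (c) from Lemma \ref{lem-ks}.

Further, the chain started from $\ominus$ stays below the one started from $\pi(\cdot\mid L)$. By stationarity of $\pi$, the latter leaves $L$ before time $t$ with probability at most $tn\pi(I_0)/\pi(L)$. Hence, for every $\vep>0$, whp $\tau\geq\e^{n(\varphi_--\varphi_0-\vep)}$.

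\subsection{Leaving the saddle}
In the rest of this section, $\nu_0$ is non-reconstructible. The following proposition is the heart of the proof:

\begin{proposition}[Both phases are accessible from the saddle]\label{prop-leave}
For every $\vep>0$, there are constants $T_\pm,t_\pm$ with the following property. For all large $n$ and every $\sigma\in A_0$, there are measures
\[
\alpha_\sigma^+\leq P_{T_+}(\oplus,\cdot),\qquad\alpha_\sigma^-\leq P_{T_-}(\ominus,\cdot),
\]
of mass $1-o(1)$ uniformly in $\sigma$, such that
\[
P_{t_\pm}(\sigma,\cdot)\geq\e^{-\vep n}\alpha_\sigma^\pm.
\]
Moreover, $\alpha^+_\sigma$ is supported on configurations with average spin at least $m_+-\vep$, and $\alpha^-_\sigma$ on configurations with average spin at most $m_-+\vep$.
\end{proposition}

\begin{proof}
By reversing all spins and the field, it suffices to construct $\alpha_\sigma^+$. We push the chain off the saddle with a small additional field $\gamma$, and show that the push is only needed until the magnetisation has increased by a small amount $\delta$.
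\medskip

\paragraph{\bf Step 1: The dynamics on the tree.}
For $\gamma\in[0,1]$, let $S_t^\gamma$ be the semigroup of the Glauber dynamics on $\T$ with field $h+\gamma$. It is monotone, and it preserves the Gibbs measures for that field \cite{Ligg85}. Information spreads at finite speed, which has two standard consequences. First, if $\emp(\sigma_n)\to\mu$, then the empirical law at time $t$ of the chain on $G_n$ with field $h+\gamma$, started from $\sigma_n$, converges in probability to $\mu S_t^\gamma$. Second, for every invariant $\mu$,
\begin{equation}\label{gronwall}
0\leq\mu S_T^\gamma(\sigma_o)-\mu S_T^0(\sigma_o)\leq C\gamma\e^{CT}.
\end{equation}

Put $\mu_t^\gamma=\nu_0S_t^\gamma$ and $m^\gamma(t)=\mu_t^\gamma(\sigma_o)$. Since $\mu_t^\gamma\succeq\nu_0S_t^0=\nu_0$, monotonicity gives $\mu^\gamma_{t+s}=\mu_s^\gamma S_t^\gamma\succeq\mu_t^\gamma$. Thus $m^\gamma$ is continuous and non-decreasing, with $m^\gamma(0)=m_0$. Note that $A_0$ is non-empty by \eqref{Ai}. Every $\mu_t^\gamma$ is therefore a limit of empirical laws on $G_n$.
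\medskip

\paragraph{\bf Step 2: Long time intervals contain almost Gibbs times.}
Let $Q_v$ resample the spin at $v$ with field $h+\gamma$, and let $\pi^\gamma$ be the corresponding Ising measure on $G_n$. The law $\zeta_t$ of the chain on $G_n$ satisfies
\[
-\frac{d}{dt}\KL(\zeta_t\|\pi^\gamma)=\sum_v\big[\KL(\zeta_t\|\zeta_tQ_v)+\KL(\zeta_tQ_v\|\zeta_t)\big]\geq2\sum_v\|\zeta_t-\zeta_tQ_v\|_{\rm TV}^2,
\]
while $\KL(\zeta_0\|\pi^\gamma)\leq Cn$. We start the chain in $A_0$, divide by $n$, test against local functions, and apply Fatou's lemma. This gives, uniformly in $\gamma\in[0,1]$,
\[
\int_0^\infty\|\mu_t^\gamma-\mu_t^\gamma Q_o\|_{\rm TV}^2\,dt\leq C.
\]
Now let $\gamma_j\to\gamma$, and take any time intervals whose lengths tend to infinity. We can choose $t_j$ in the $j$th interval such that the integrand for $\gamma_j$ at $t_j$ tends to zero. Every limit point of $\mu_{t_j}^{\gamma_j}$ is invariant, and is preserved by single-site resampling. Hence,
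\begin{equation}\label{gibbslimit}
\text{every limit point of $\mu_{t_j}^{\gamma_j}$ is a Gibbs measure for $h+\gamma$ that dominates $\nu_0$.}
\end{equation}
The same argument applies to the chain started from $\oplus$, with $\gamma=0$. Its magnetisation is non-increasing, and Gibbs measures have mean spin at most $m_+$. Therefore,
\begin{equation}\label{top}
\lim_{T\to\infty}\delta_\oplus S_T^0(\sigma_o)\leq m_+.
\end{equation}

\paragraph{\bf Step 3: The duration of the descent does not depend on the push.}
Fix $\delta\in(0,m_+-m_0)$. By \eqref{gibbslimit} and Lemma \ref{lem-above}, $\lim_{t\to\infty}m^\gamma(t)\geq m_+$ for every $\gamma>0$. So there is a time $t_\gamma$ with $m^\gamma(t_\gamma)=m_0+\delta$. We claim that
\begin{equation}\label{descent}
\lim_{T\to\infty}\liminf_{\gamma\searrow0}m^\gamma(t_\gamma+T)\geq m_+.
\end{equation}
Otherwise, there are $c>0$, $\gamma_j\to0$ and $T_j\to\infty$ such that
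\[
m_0+\delta\leq m^{\gamma_j}(t)\leq m_+-c\qquad\text{for all }t\in[t_{\gamma_j},t_{\gamma_j}+T_j].
\]
By \eqref{gibbslimit} and Lemma \ref{lem-above}, some sequence $\mu_{t_j}^{\gamma_j}$ then converges to $\mu=(1-a)\nu_0+a\nu_+$, where $0<a<1$.

This contradicts expansion. Indeed, let $u_r(v)$ be the indicator that the average spin in the $r$-ball of $\T$ around $v$ exceeds $(m_0+m_+)/2$, and let $o'$ be a neighbour of $o$. Every empirical law on $G_n$, and hence also $\mu$, satisfies
\[
\mu\big(u_r(o)\neq u_r(o')\big)\geq c\min\big\{\mu(u_r(o)=0),\,\mu(u_r(o)=1)\big\},
\]
with $c>0$ independent of $r$. Correlations under $\nu_0$ and $\nu_+$ tend to zero with the distance, so the averages over large balls concentrate around $m_0$ and $m_+$, respectively. As $r\to\infty$, the left-hand side thus tends to zero, and the right-hand side to $c\min\{a,1-a\}$. This proves \eqref{descent}.
\medskip

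\paragraph{\bf Step 4: The coupling on $G_n$.}
Suppose that $\eta$ and $\eta'$ differ at $k\leq2\delta n$ vertices. Require that, during a time interval of length $\delta$, exactly these vertices are updated, once each and to the desired value. This shows that
\begin{equation}\label{flip}
P_\delta(\eta,\eta')\geq\e^{-\delta n}(c\delta)^k\geq\e^{-\vep n/2},
\end{equation}
provided that $\delta$ is small enough. Fix such a $\delta<\vep/3$. By \eqref{gronwall}, \eqref{top} and \eqref{descent}, we can choose first $T$ large and then $\gamma$ small, such that
\begin{equation}\label{choice}
m_+-2\delta\leq\mu^\gamma_{t_\gamma}S_T^0(\sigma_o)\leq\delta_\oplus S_T^0(\sigma_o)\leq m_++\delta.
\end{equation}

Let $\sigma\in A_0$. The following limits are uniform in $\sigma$, because the empirical laws of {\em every} sequence of configurations in $A_0$ converge to $\nu_0$.

Start two coupled chains $X\leq Y$ from $\sigma$, with fields $h$ and $h+\gamma$. At time $t_\gamma$, their average spins converge in probability to $m_0$ and $m_0+\delta$. Since they are ordered, the event $\mathcal E_1$ that they then differ at no more than $2\delta n$ vertices holds whp.

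Next, using fresh randomness, start two coupled chains $Y'\leq Y^\oplus$ with field $h$ from $Y_{t_\gamma}$ and from $\oplus$. Let $\mathcal E_2$ be the event that $Y'_T$ and $Y_T^\oplus$ differ at no more than $2\delta n$ vertices, and that $Y_T^\oplus$ has average spin at least $m_+-\vep$. By \eqref{choice}, this event also holds whp.

By \eqref{flip}, $P_{t_\gamma+\delta}(\sigma,\cdot)\geq\e^{-\vep n/2}\,\pp(Y_{t_\gamma}\in\cdot\,,\mathcal E_1)$. Applying $P_T$, and then \eqref{flip} once more, we obtain
\[
P_{t_\gamma+T+2\delta}(\sigma,\cdot)\geq\e^{-\vep n}\,\pp\big(Y_T^\oplus\in\cdot\,,\mathcal E_1\cap\mathcal E_2\big).
\]
The probability on the right-hand side defines $\alpha_\sigma^+$, with $T_+=T$ and $t_+=t_\gamma+T+2\delta$.
\end{proof}

\subsection{The upper bounds}
We now combine the two halves of Proposition \ref{prop-leave}. Take $\vep<m_0-m_-$, so that $\alpha_\sigma^-$ is supported on $L$. For $\sigma\in A_0$, reversibility and the Cauchy--Schwarz inequality give
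\begin{align*}
P_{T_-+t_-}(\ominus,\sigma)&=\sum_\eta P_{T_-}(\ominus,\eta)\frac{\pi(\sigma)}{\pi(\eta)}P_{t_-}(\sigma,\eta)\\
&\geq\e^{-\vep n}\pi(\sigma)\sum_{\eta\in L}\frac{\alpha_\sigma^-(\eta)^2}{\pi(\eta)}\geq\e^{-\vep n}\frac{\pi(\sigma)}{2\pi(L)}.
\end{align*}
Put $t=T_-+t_-+t_+$ and $\alpha=\sum_{\sigma\in A_0}\pi(\sigma\mid A_0)\alpha_\sigma^+$. Then $\alpha\leq P_{T_+}(\oplus,\cdot)$ has mass $1-o(1)$. By \eqref{Ai} and Lemma \ref{lem-upper}, for large $n$,
\begin{equation}\label{minor}
P_t(\ominus,\cdot)\geq p_n\alpha,\qquad\text{where}\qquad p_n=\e^{-n(\varphi_--\varphi_0+3\vep)}.
\end{equation}

\paragraph{\bf The nucleation time.}
Take also $\vep<m_+-a$. By \eqref{minor} and monotonicity, from any starting point the average spin at time $t$ is at least $a$ with probability at least $p_n/2$. Thus $\E[\tau]\leq2t/p_n$. Together with Section \ref{sec-lb}, this proves the claim on $\tau$.
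\medskip

\paragraph{\bf The spectral gap.}
There is an {\em increasing} eigenfunction $f$ with $P_sf=\e^{-\lambda s}f$. Indeed, the increasing functions span all functions, so one of them, say $f_0$, has a non-zero projection on this eigenspace. That projection is the limit of the increasing functions $\e^{\lambda s}P_s(f_0-\pi(f_0))$ as $s\to\infty$.

Normalise $f$ so that $f(\oplus)-f(\ominus)=1$. Since $\pi(f)=0$, we have $|f|\leq1$. The function $u=f-f(\ominus)$ takes values in $[0,1]$, and satisfies
\[
P_tu(\ominus)\leq\lambda t,\qquad P_{T_+}u(\oplus)\geq1-\lambda T_+.
\]
Therefore, by \eqref{minor},
\[
\lambda t\geq p_n\alpha(u)\geq p_n\big(1-\lambda T_+-o(1)\big),
\]
so that $\lambda\geq p_n/(2t+2T_+)$ for large $n$. Reversing all spins and the field gives the same bound with $\varphi_+$ in place of $\varphi_-$. As $\vep$ is arbitrary, $1/\lambda\leq\e^{n\Delta+o(n)}$. This proves part (b), and completes the proof of Theorem \ref{thm-ising}.\qed

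\section{Rank-2 approximation of the dynamics: Proof of Theorem \ref{thm-rc}}\label{sec-rank2}
In this section, we compare the random cluster dynamics with an Ising dynamics. We first set up the coupling, then prove the upper and the lower bounds, and finally deduce the corollaries.

\subsection{A joint measure on spins and edges}
Following \cite{CanHof25}, we choose the Ising parameters as
\begin{equation}\label{param}
\e^{4J}=(1+w)(1+w/\kappa),\qquad\e^{4k}=\frac{1+w}{1+w/\kappa},\qquad h=dk+\frac12\log\frac{\e^B}\kappa.
\end{equation}
The substitution $x=k+\frac12\log(y/\kappa)$ turns \eqref{bp} into $x=g(x)$, and gives
\[
\Phi(y)=\varphi(x)+\tfrac12\log(\kappa\e^B)+\tfrac12dJ.
\]
Thus the two definitions of $\Delta$ agree, the saddle is $\nu_0$, and $\varrho=F'(x_0)$.

Define a measure on pairs $(\sigma,\omega)$ by
\[
\hat\pi(\sigma,\omega)\propto(\kappa\e^{-B})^{|\{v\colon\sigma_v=-\}|}\prod_{uv\in\omega}\Big(w\,\mathbf 1_{\{\sigma_u=\sigma_v=+\}}+\frac w\kappa\,\mathbf 1_{\{\sigma_u=\sigma_v=-\}}\Big).
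\]
Summing over $\omega$ gives the edge weights $1+w$, $1$ and $1+w/\kappa$ for the spin pairs $++$, $+-$ and $--$. These equal $\e^{J+J\sigma\sigma'+k(\sigma+\sigma')}$. Since $G_n$ is $d$-regular, the spin marginal of $\hat\pi$ is the Ising measure $\pi$. Given $\sigma$, the edges are independent. Given $\omega$, the clusters receive independent spins, and a cluster $K$ with $e(K)$ edges is plus with probability
\[
a(K)=\big(1+\kappa^{|K|-e(K)}\e^{-B|K|}\big)^{-1}\in[1/q,1].
\]
The edge marginal of $\hat\pi$ is $\hat\phi(\omega)\propto w^{|\omega|}\prod_Ka(K)^{-1}$.

For a cluster that is a tree, $a(K)^{-1}$ is the factor in \eqref{rc}. For any other cluster, both factors lie in $[1,q]$. For every $R$, the number of clusters that contain a cycle is at most $n/R$ plus the number of cycles of $G_n$ that are shorter than $R$. Consequently,
\begin{equation}\label{ratio}
\max_\omega\big|\log\big(\phi_n(\omega)/\hat\phi(\omega)\big)\big|=o(n).
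\end{equation}

For a measure $\mu$ on a discrete cube, let $\nabla_jf$ be the change in $f$ when coordinate $j$ is flipped, and define
\[
\lambda^*(\mu)=\inf_f\frac{\sum_j\mu((\nabla_jf)^2)}{\Var_\mu(f)}.
\]
For each of $\pi$, $\phi_n$ and $\hat\phi$, flipping one coordinate changes probabilities by a bounded factor. Hence $\lambda^*$ is within a constant factor of the spectral gap of the Glauber dynamics, and \eqref{gapmix} applies. By \eqref{ratio}, $\lambda^*(\phi_n)=\e^{o(n)}\lambda^*(\hat\phi)$, so that it suffices to study $\hat\phi$.

\subsection{The upper bound}
The edge dynamics is at least as fast as the spin dynamics:

\begin{lemma}[Comparison of spectral gaps]\label{lem-compare}
There is a $c>0$ such that $\lambda^*(\hat\phi)\geq c\lambda^*(\pi)$.
\end{lemma}

\begin{proof}
Let $f$ be a function of $\omega$. Put $\mathcal D=\sum_e\hat\phi((\nabla_ef)^2)$ and $\bar f(\sigma)=\hat\pi(f\mid\sigma)$. The edges are independent given $\sigma$, so the Efron--Stein inequality yields $\hat\pi(\Var(f\mid\sigma))\leq\mathcal D$.

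Let $\omega_v$ be $\omega$ with the $d$ edges at $v$ removed. Its conditional law given $\sigma$ does not depend on $\sigma_v$. Thus $\nabla_v\bar f=\nabla_v\hat\pi(f(\omega)-f(\omega_v)\mid\sigma)$. We apply Jensen's inequality, and remove the edges at $v$ one by one, to get
\[
\pi\big((\nabla_v\bar f)^2\big)\leq C\hat\phi\big((f(\omega)-f(\omega_v))^2\big)\leq C\sum_{e\ni v}\hat\phi\big((\nabla_ef)^2\big).
\]
Here we again used that single flips change probabilities by bounded factors. Summing over $v$ gives $\Var_\pi(\bar f)\leq C\mathcal D/\lambda^*(\pi)$. Finally, $\lambda^*(\pi)\leq C$, as the test function $\sigma_v$ shows. Hence $\Var_{\hat\phi}(f)\leq C\mathcal D/\lambda^*(\pi)$.
\end{proof}

\subsection{The lower bounds}
The reverse comparison is not automatic, since an edge update can change the spin of a large cluster. We instead construct a bottleneck directly. This is where the condition $y_-\geq1$ enters.

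\begin{lemma}[The bottleneck for the edge dynamics]\label{lem-bottle}
For $(\beta,B)\in\mathcal M$,
\[
\frac1{\lambda^*(\hat\phi)}\geq\e^{-o(n)}\,\frac{\min\{Z(A_-),Z(A_+)\}}{Z(I_0)}.
\]
\end{lemma}

\begin{proof}
Fix $R$, and call a cluster {\em large} when it has at least $R$ vertices. Put $b_i=(1+m_i)/2$, and define
\[
S(\omega)=\sum_{K\text{ large}}|K|+\sum_{K\text{ not large}}a(K)|K|,\qquad\hat L=\{\omega\colon S(\omega)\leq b_0n\}.
\]
Flipping an edge changes $S$ by at most $2R$. We bound the weight of the boundary of $\hat L$ from above, and the weights of its two sides from below.
\medskip

\paragraph{\bf The boundary.}
Given $\omega$, all large clusters are plus with probability at least $q^{-n/R}$. Conditionally on this event, the number of plus spins has mean $S(\omega)$ and variance at most $Rn$. If $|S(\omega)-b_0n|\leq2R$, then Chebyshev's inequality gives $\sigma\in I_0$ with conditional probability at least $1/2$. Hence,
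\begin{equation}\label{bdry}
\hat\phi\big(|S-b_0n|\leq2R\big)\leq2q^{n/R}\pi(I_0).
\end{equation}

\paragraph{\bf The two sides.}
Let $i=\pm$ and $\sigma\in A_i$, and sample $\omega$ given $\sigma$. Since $S/n$ is an average of a bounded local function, it converges in probability, uniformly over $\sigma\in A_i$, to its analogue $b_{i,R}$ on the tree. There the spins have law $\nu_i$, and the edges are sampled by the same rule. By the Gibbs property of $\nu_i$, a finite cluster $K$ is plus with conditional probability $a(K)$. Writing $K_o$ for the cluster of the root, we get
\[
b_{i,R}=\pp_{\nu_i}\big(\sigma_o=+\text{ or }|K_o|\geq R\big).
\]
In particular, $b_{+,R}\geq b_+>b_0$.

Under $\nu_-$, a minus cluster is a branching process. Each child of a minus vertex joins it with probability
\[
\frac{\kappa+w}{y_-+\kappa+w}\cdot\frac w{\kappa+w}=\frac w{y_-+\kappa+w}.
\]
On the other hand,
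\[
1>g'(x_-)=\frac{(d-1)w}{y_-+\kappa+w}\cdot\frac{(1+w)y_-+\kappa y_-}{(1+w)y_-+\kappa},
\]
and the last factor is at least one because $y_-\geq1$. The branching process is therefore subcritical, and $b_{-,R}\to b_-<b_0$ as $R\to\infty$. We conclude that, for all large $R$ and then large $n$,
\begin{equation}\label{sides}
\hat\phi(\hat L)\geq\pi(A_-)/2,\qquad\hat\phi(\hat L^c)\geq\pi(A_+)/2.
\end{equation}

Take the indicator of $\hat L$ as a test function. By \eqref{bdry} and \eqref{sides},
\[
\frac1{\lambda^*(\hat\phi)}\geq\frac{c}{n}\,q^{-n/R}\,\frac{\min\{Z(A_-),Z(A_+)\}}{Z(I_0)}.
\]
Since $R$ can be taken arbitrarily large, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rc}]
Part (a) follows from Lemma \ref{lem-bottle}, \eqref{Ai} and Lemma \ref{lem-upper}. Part (c) follows in the same way, now using Lemma \ref{lem-ks}. For part (b), combine part (a) with Lemma \ref{lem-compare} and Theorem \ref{thm-ising}.
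\end{proof}

\subsection{Proofs of Corollaries \ref{cor-range} and \ref{cor-sw}}
It remains to check non-reconstruction in the stated ranges.

\begin{proof}[Proof of Corollary \ref{cor-range}]
For (a), recall that $g'<1$ on $(-\infty,x_-]$. On $\mathcal M$, this half-line contains the point corresponding to $y=1$, at which $g'=(d-1)w/(w+q)$. Thus $w<q/(d-2)$, and \eqref{param} gives
\[
\e^{4J}<\frac{(d-1+\kappa)(d-1+\kappa^{-1})}{(d-2)^2}.
\]
Condition \eqref{smallq} states precisely that the numerator is at most $(\sqrt{d-1}+1)^4$. It therefore implies that $\e^{2J}<(\sqrt{d-1}+1)/(\sqrt{d-1}-1)$, which is equivalent to $(d-1)\vartheta^2<1$. Now apply Lemma \ref{lem-nonrec}. The right-hand side of \eqref{smallq} increases with $d$, and exceeds $14.4$ for $d=3$. This gives the range $q\leq15$, and the second range is immediate.

For (b), the solution $y_0$ merges with $y_+$ as $\beta\searrow\beta_u$, and with $y_-$ as $\beta\nearrow\beta_s$. In both cases $(d-1)\varrho\to1$, while $\vartheta$ stays bounded away from one. So Lemma \ref{lem-nonrec} applies again.

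For (c), at $\beta=\beta_c$ and $B=0$ we have $h=0$, so that $x_0=0$ and $\varrho=\vartheta$. By \cite{BleRuiZag95}, the saddle is non-reconstructible when $(d-1)\vartheta^2\leq1$, and Theorem \ref{thm-rc}(b) applies. Otherwise, Theorem \ref{thm-rc}(c) applies. Further, with $z=\log\kappa$,
\[
\e^{2J}=\frac{\kappa^{1/d}(\kappa-1)}{\kappa-\kappa^{2/d}}=\frac{\sinh(z/2)}{\sinh(z/2-z/d)}.
\]
This expression increases strictly from $d/(d-2)$ to infinity as $z$ runs over $(0,\infty)$. Hence \eqref{qstar} has a unique solution, and $(d-1)\vartheta^2\leq1$ if and only if $q\leq q_\star(d)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sw}]
By Ullrich \cite{Ullr14}, on every graph the spectral gaps of the Swendsen--Wang dynamics and of the single-edge heat-bath dynamics differ by a factor that is at most polynomial in the number of edges. The Swendsen--Wang chain is reversible with non-negative spectrum, so \eqref{gapmix} holds for it as well, with $1/\lambda-1$ in the lower bound. The two mixing times therefore have the same exponential rate.
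\end{proof}

\begin{thebibliography}{99}

\bibitem{BacSze18} \'A.~Backhausz and B.~Szegedy. On large-girth regular graphs and random processes on trees. {\em Random Structures Algorithms}, {\bf 53}, 2018.

\bibitem{BenBorCsi23} F.~Bencs, M.~Borb\'enyi, and P.~Csikv\'ari. Random cluster model on regular graphs. {\em Comm. Math. Phys.}, {\bf 399}(1):203--248, 2023.

\bibitem{BlaGhe21} A.~Blanca and R.~Gheissari. Random-cluster dynamics on random regular graphs in tree uniqueness. {\em Comm. Math. Phys.}, {\bf 386}, 2021.

\bibitem{BleRuiZag95} P.~Bleher, J.~Ruiz, and V.~Zagrebnov. On the purity of the limiting Gibbs state for the Ising model on the Bethe lattice. {\em J. Stat. Phys.}, {\bf 79}, 1995.

\bibitem{Boll88} B.~Bollob\'as. The isoperimetric number of random regular graphs. {\em European J. Combin.}, {\bf 9}, 1988.

\bibitem{BovHol15} A.~Bovier and F.~den Hollander. {\em Metastability: a potential-theoretic approach}. Springer, 2015.

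\bibitem{CanHof25} V.~H.~Can and R.~van der Hofstad. Random cluster models on random graphs. arXiv preprint, 2025.

\bibitem{CanHofKum21} V.~H.~Can, R.~van der Hofstad, and T.~Kumagai. Glauber dynamics for Ising models on random regular graphs: cut-off and metastability. {\em ALEA Lat. Am. J. Probab. Math. Stat.}, {\bf 18}, 2021.

\bibitem{CipRicZam26} R.~Cipolloni, F.~Ricci-Tersenghi, and F.~Zamponi. Transition path sampling in Ising models on heterogeneous graphs. arXiv:2604.18412, 2026.

\bibitem{CojEftJaaKanKap18} A.~Coja-Oghlan, C.~Efthymiou, N.~Jaafari, M.~Kang, and T.~Kapetanopoulos. Charting the replica symmetric phase. {\em Comm. Math. Phys.}, {\bf 359}, 2018.

\bibitem{CojGalGolRavSteVig23} A.~Coja-Oghlan, A.~Galanis, L.~A.~Goldberg, J.~B.~Ravelomanana, D.~\v Stefankovi\v c, and E.~Vigoda. Metastability of the Potts ferromagnet on random regular graphs. {\em Comm. Math. Phys.}, {\bf 401}(1):185--225, 2023.

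\bibitem{DanHes91} E.~N.~Dancer and P.~Hess. Stability of fixed points for order-preserving discrete-time dynamical systems. {\em J. Reine Angew. Math.}, {\bf 419}, 1991.

\bibitem{DemMonSlySun14} A.~Dembo, A.~Montanari, A.~Sly, and N.~Sun. The replica symmetric solution for Potts models on $d$-regular graphs. {\em Comm. Math. Phys.}, {\bf 327}(2):551--575, 2014.

\bibitem{Domm17} S.~Dommers. Metastability of the Ising model on random regular graphs at zero temperature. {\em Probab. Theory Related Fields}, {\bf 167}, 2017.

\bibitem{DomHolJovNar17} S.~Dommers, F.~den Hollander, O.~Jovanovski, and F.~R.~Nardi. Metastability for Glauber dynamics on random graphs. {\em Ann. Appl. Probab.}, {\bf 27}, 2017.

\bibitem{Frie08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. {\em Mem. Amer. Math. Soc.}, {\bf 195}, 2008.

\bibitem{GalSteVigYan16} A.~Galanis, D.~\v Stefankovi\v c, E.~Vigoda, and L.~Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. {\em SIAM J. Comput.}, {\bf 45}(6):2004--2065, 2016.

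\bibitem{GhePerYap25} R.~Gheissari, W.~Perkins, and C.~Yap. Fixed-magnetization Ising on random graphs up to reconstruction. arXiv preprint, 2025.

\bibitem{Hagg96} O.~H\"aggstr\"om. The random-cluster model on a homogeneous tree. {\em Probab. Theory Related Fields}, {\bf 104}, 1996.

\bibitem{HelJenPer23} T.~Helmuth, M.~Jenssen, and W.~Perkins. Finite-size scaling, phase coexistence, and algorithms for the random cluster model on random graphs. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, {\bf 59}(2):817--848, 2023.

\bibitem{Holl71} R.~Holley. Free energy in a Markovian model of a lattice spin system. {\em Comm. Math. Phys.}, {\bf 23}, 1971.

\bibitem{LevPer17} D.~A.~Levin and Y.~Peres. {\em Markov chains and mixing times}. American Mathematical Society, second edition, 2017.

\bibitem{Li26} Z.~Li. Near linear mixing of random-cluster Glauber dynamics on random regular graphs. arXiv:2611.05794, 2026.

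\bibitem{Ligg85} T.~M.~Liggett. {\em Interacting particle systems}. Springer, 1985.

\bibitem{MarSinWei07} F.~Martinelli, A.~Sinclair, and D.~Weitz. Fast mixing for independent sets, colorings, and other models on trees. {\em Random Structures Algorithms}, {\bf 31}, 2007.

\bibitem{Nacu03} \c S.~Nacu. Glauber dynamics on the cycle is monotone. {\em Probab. Theory Related Fields}, {\bf 127}, 2003.

\bibitem{Shri23} C.~Shriver. Free energy, Gibbs measures, and Glauber dynamics for nearest-neighbor interactions. {\em Comm. Math. Phys.}, {\bf 398}, 2023.

\bibitem{Ullr14} M.~Ullrich. Rapid mixing of Swendsen--Wang dynamics in two dimensions. {\em Dissertationes Math.}, {\bf 502}, 2014.

\end{thebibliography}

\end{document}
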